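\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{qu}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\La}{\Lambda}
\newcommand{\pa}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{The Euler characteristic sign conjecture fails away from the prime two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every even $n\ge14$, we construct a closed $n$-manifold $M$ whose universal cover is $\Z[1/2]$-acyclic and for which $(-1)^{n/2}\chi(M)<0$. Thus the Hopf--Thurston sign rule fails for rationally aspherical manifolds, and for torsion-free Poincar\'e duality groups over every field of characteristic different from $2$.
\end{abstract}

\maketitle

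\section{Introduction}

The \emph{Hopf--Thurston conjecture} predicts that a closed aspherical manifold of even dimension $n$ satisfies $(-1)^{n/2}\chi\ge0$. It would follow from the \emph{Singer conjecture}, according to which the $L^2$-Betti numbers of such a manifold vanish outside the middle dimension. Both conclusions involve only homology in characteristic zero. One can therefore ask whether they hold as soon as the universal cover is rationally acyclic.

For the Singer conjecture, Avramidi \cite{av} showed that the answer is no. Avramidi--Okun--Schreve \cite{aos} then disproved its mod $p$ analogue for odd $p$, starting in dimension $7$. These constructions produce homology outside the middle dimension, but they do not show that it can outweigh the middle homology. As far as we know, the question for the Euler characteristic has remained open. On the positive side, Davis--Okun \cite{do} proved the inequality for the rational homology $4$-manifolds that come from right-angled Coxeter groups, and the Singer conjecture in dimension $4$ is the subject of the recent preprint \cite{oai}. The preprints \cite{gal,links} use characteristic $2$ to prove the combinatorial form of the sign conjecture, due to Charney--Davis \cite{cd}, for all flag $\mathbb F_2$-homology spheres.

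Write $\La=\Z[1/2]$. A connected space is \emph{$\La$-aspherical} if its universal cover is $\La$-acyclic, or equivalently if its higher homotopy groups are $2$-primary torsion groups. Our main result is the following.

\begin{thm}\label{thm:main}
For every even $n\ge14$ there is a closed orientable $\La$-aspherical PL $n$-manifold $M$, with torsion-free fundamental group, such that
\[(-1)^{n/2}\chi(M)<0.\]
\end{thm}

The group $\pi_1(M)$ is finitely presented. It is an $n$-dimensional Poincar\'e duality group over $\La$, hence over $\mathbb Q$ and over $\mathbb F_p$ for all odd $p$, and its Euler characteristic is $\chi(M)$. We stress that Theorem \ref{thm:main} does not decide the original conjecture, in which the universal cover is contractible.

The difficulty with any construction of this kind is that closing up a manifold with boundary adds a large term to the Euler characteristic. For a product of two odd-dimensional manifolds, however, the closing can be done one factor at a time, and the outcome has Euler characteristic zero. We alter such a product along a part of its boundary with $O(R)$ simplices. This makes it possible to perform $R^2$ surgeries in the middle dimension, each of which moves the Euler characteristic in the forbidden direction. The factors come from our second result.

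\begin{thm}\label{thm:blocks}
For $k=3$ and $k=4$ there is a compact connected orientable smooth $(k+3)$-manifold $U$, whose boundary contains disjoint copies $N_0,N_1$ of a compact connected $(k+2)$-manifold $N$, with the following properties.
\begin{enumerate}
\item[(i)] $U$ is obtained from a manifold $U^\circ$ by attaching one $k$-handle away from $N_0\cup N_1$, and $H_*(U^\circ,N_0;\La[\pi_1U])=0$.
\item[(ii)] Let $U_R$ be a chain of $R\ge1$ copies of $U$, with $N_1$ in each copy glued to $N_0$ in the next. Then $U_R$ is $\La$-aspherical and $\pi_1(U_R)$ is torsion-free.
\end{enumerate}
\end{thm}

The point is that $N$ stays fixed while $R$ grows. The groups $\pi_1(U_R)$ are among Leary's generalized Bestvina--Brady groups \cite{leary}. That inverting primes lowers the dimension needed to thicken a complex is the theme of \cite{av}. Our thickening is an explicit form of the fact, exploited in \cite{aos}, that the van Kampen obstruction has order two.

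\medskip
\noindent{\it Structure of paper.} Section \ref{sec:tools} collects what we need about reflections and embedded spheres. Section \ref{sec:main} deduces Theorem \ref{thm:main} from Theorem \ref{thm:blocks}, which is proved in Section \ref{sec:blocks}. Section \ref{sec:remarks} discusses the limits of the method.

\section{Reflections and embedded spheres}\label{sec:tools}

We use Davis's reflection trick \cite[Chapters 8 and 11]{davis}, applied to only a part of the boundary.

\begin{defn}
A \emph{mirror structure} on a compact connected PL $n$-manifold $V$ is a finite family $(V_s)_{s\in S}$ of nonempty compact subpolyhedra of $\pa V$, such that $V$ is locally modeled on $[0,\infty)^n$ with the mirrors corresponding to distinct coordinate faces. Not every face need be a mirror. The closure of $\pa V\setminus\bigcup V_s$ is the \emph{free boundary}. A \emph{lifted mirror} is a component of the preimage of a mirror in the universal cover $\wt V$. The structure is \emph{good} if every nonempty collection of pairwise intersecting lifted mirrors has nonempty, $\La$-acyclic intersection.
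\end{defn}

Let $V^\sharp$ be the quotient of $(\Z/2)^S\times V$ by the relations $(g,x)\sim(gs,x)$ for $x\in V_s$. It is a compact connected PL manifold, orientable if $V$ is, and its boundary is the union of the copies of the free boundary. Choose a triangulation in which the mirrors are subcomplexes, and let $m(\sigma)$ be the number of mirrors containing the simplex $\sigma$. We set
\begin{equation}\label{eq:chi}
\chi^\sharp(V):=2^{-|S|}\chi(V^\sharp)=\sum_\sigma(-1)^{\dim\sigma}\,2^{-m(\sigma)}.
\end{equation}

\begin{lem}[Davis]\label{lem:reflect}
If $V$ is $\La$-aspherical and the mirror structure is good, then $V^\sharp$ is $\La$-aspherical. If in addition $\pi_1(V)$ is torsion-free, then so is $\pi_1(V^\sharp)$.
\end{lem}

\begin{proof}
Let $W$ be the right-angled Coxeter group with one generator for each lifted mirror, two generators commuting when the mirrors meet. The basic construction $\mathcal U=(W\times\wt V)/\!\sim$ covers $V^\sharp$, with deck group the kernel of $W\rtimes\pi_1(V)\to(\Z/2)^S$. Add the chambers $w\wt V$ in order of the length of $w$. Each chamber after the first meets the earlier ones in a union of pairwise intersecting lifted mirrors \cite[\S8.1]{davis}. By Mayer--Vietoris this union is $\La$-acyclic, and in particular connected. Hence $\mathcal U$ is simply connected and $\La$-acyclic.

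If $\pi_1(V)$ is torsion-free, an element of finite order in $W\rtimes\pi_1(V)$ lies in $W$. It is then conjugate into a subgroup generated by commuting generators, and such a subgroup injects into $(\Z/2)^S$.
\end{proof}

\noindent{\it Example 1 (Dual cells).} Let $Y\subset\pa V$ be a compact triangulated submanifold of codimension $0$. After a barycentric subdivision $Y$ is flag. Take as mirrors the cells of $Y$ dual to its vertices. This structure is good, because covers of flag complexes are flag and nonempty intersections of dual cells are cones. The free boundary is the closure of $\pa V\setminus Y$.

\medskip
\noindent{\it Example 2 (Products).} If $V$ and $V'$ are $\La$-aspherical and have good mirror structures, then the mirrors $V_s\times V'$ and $V\times V'_{s'}$ form a good structure on $V\times V'$. We have $\chi^\sharp(V\times V')=\chi^\sharp(V)\chi^\sharp(V')$.

\medskip
If $\dim V$ is odd, then $\chi(V^\sharp)=\frac12\chi(\pa V^\sharp)$. In that case
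\begin{equation}\label{eq:odd}
|\chi^\sharp(V)|\le\text{the number of simplices in the free boundary of }V.
\end{equation}

We also need a standard consequence of the Whitney trick. Write $\lambda$ for the equivariant intersection form, with values in the group ring.

\begin{lem}\label{lem:spheres}
Let $Q$ be a connected oriented smooth $2r$-manifold, where $r=3$ or $r=7$. Suppose that $a_1,\dots,a_l\in\pi_r(Q)$ satisfy $\lambda(a_i,a_j)=0$ for all $i,j$. Then $2a_1,\dots,2a_l$ are represented by disjoint embedded spheres with trivial normal bundles.
\end{lem}

\begin{proof}
Represent the $a_i$ by immersions. Since $r$ is odd, Wall's self-intersection $\mu$ takes values in $\Z[\pi_1Q]/\{\nu+\bar\nu\}$. In this group $2\mu(a)=\lambda(a,a)$ and $\mu(2a)=2\mu(a)+\lambda(a,a)$ \cite[Theorem 5.2]{wall}. So all intersection and self-intersection numbers of the $2a_i$ vanish, and the Whitney trick gives disjoint embeddings. The normal bundles are trivial because $\pi_2(SO(3))=\pi_6(SO(7))=0$.
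\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{proof}
Taking the product with a surface of genus two raises the dimension by $2$ and reverses the sign of $\chi$. So it suffices to find a $14$-dimensional example with $\chi>0$. The construction depends on an integer $R$, and all implied constants are independent of $R$.

\step{Step 1 (Three $7$-manifolds).}
Let $(U^+,N^+)$ and $(U^-,N^-)$ be given by Theorem \ref{thm:blocks} for $k=3$ and $k=4$, respectively. Using $N_0$ in the first link of each chain, put
\[C_+=U^+_R\times[0,1],\quad F_+=N_0^+\times[0,1],\qquad C_-=U^-_R,\quad F_-=N_0^-.\]
Thus $C_\pm$ is a $\La$-aspherical $7$-manifold and $F_\pm\subset\pa C_\pm$. Write $\pi_\pm=\pi_1(C_\pm)$. The manifold $C_+$ has $R$ distinguished $3$-handles, and $C_-$ has $R$ distinguished $4$-handles. Let $C_\pm^\circ$ be the result of removing them.

By (i), the relative chain complex of $(U^\circ,N_0)$ over $\La[\pi_1U]$ is contractible, so it stays acyclic under any change of coefficients. Adding one link at a time and using excision, we get $H_*(C_\pm^\circ,F_\pm;\La\pi_\pm)=0$. Therefore
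\begin{itemize}
\item $H_*(C_+,F_+;\La\pi_+)$ is free on classes $x_1,\dots,x_R$ of degree $3$, and
\item $H_*(C_-,F_-;\La\pi_-)$ is free on classes $y_1,\dots,y_R$ of degree $4$.
\end{itemize}
Each class is represented by one lift of the core of its handle plus a chain over $C_\pm^\circ$. For any given $t\in(0,1)$, all the $x_i$ can be represented over $U_R^+\times\{t\}$.

Let $C$ be obtained by plumbing the $i$-th handle $D^3\times D^4$ of $C_+$ with the $i$-th handle $D^4\times D^3$ of $C_-$, at the centers of their cores, for every $i$. Then $C=C_+\cup C_-$, and $C_+\cap C_-$ consists of $R$ balls that miss $C_\pm^\circ$. So $C$ is $\La$-aspherical, and $\pi_1(C)$ is the free product of $\pi_+$, $\pi_-$ and a free group. The chains $x_i$ and $y_j$ have disjoint images in $C$ if $i\ne j$. If $i=j$ they meet in a single transverse point, on the two cores.

Finally let $E=U_R^+\times S^1$, which we regard as the double of $C_+$ along $U_R^+\times\{0,1\}$. In particular $C_+\subset E$. Our three $7$-manifolds, each with a chosen part of its boundary, are
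\[(C,\;F_+\sqcup F_-),\qquad (C_-,\;F_-),\qquad (E,\;N_0^+\times S^1).\]

The manifold $C$ is a chain of $R$ copies of one plumbed manifold. Triangulate that manifold once, so that its two ends are triangulated alike and $U^-$, $U^+\times[0,1]$ and $U^+\times\{0,1\}$ are subcomplexes. This gives triangulations of $C$, $C_-$ and $E$ which agree on their copies of $C_\pm$. Subdivide twice, and give each of the three the mirror structure of Example 1 whose free boundary is the chosen part. Each has $O(R)$ simplices, and its free boundary has $O(1)$ simplices. By \eqref{eq:odd},
\begin{equation}\label{eq:small}
\chi^\sharp(C),\ \chi^\sharp(C_-),\ \chi^\sharp(E)=O(1).
\end{equation}

\step{Step 2 (Gluing three products).}
Consider the $14$-manifolds
\[X_0=C\times C,\qquad X_1=E\times C_-,\qquad X_2=C_-\times E\]
with their product mirror structures, and the products of pairs
\[(P_1,J_1)=(C_+,F_+)\times(C_-,F_-),\qquad (P_2,J_2)=(C_-,F_-)\times(C_+,F_+).\]
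For instance, $J_1=(F_+\times C_-)\cup(C_+\times F_-)$. For $a=1,2$, the manifold $P_a$ lies $\pi_1$-injectively in both $X_0$ and $X_a$. The set $J_a$ is a connected $13$-dimensional submanifold of the free boundary of each. In $X_0$ we have $J_1\cap P_2=J_2\cap P_1=\emptyset$, since $F_\pm\cap C_\mp=\emptyset$.

Join $X_0$ to $X_a$ by a tube $J_a\times[0,1]$ for $a=1,2$, and round corners. The result is a compact orientable smooth manifold $V_0$. For comparison, let $\widehat V\supset V_0$ be the space obtained by using $P_a\times[0,1]$ in place of $J_a\times[0,1]$. It is a tree of $\La$-aspherical spaces with $\pi_1$-injective attaching maps. Hence it is $\La$-aspherical, its fundamental group $\Pi$ is torsion-free, and each $\pi_1(X_a)$ injects into $\Pi$.

The image of $\pi_1(J_a)$ in $\pi_1(P_a)$ contains both direct factors, so it is the whole group. By van Kampen's theorem, $\pi_1(V_0)=\Pi$. By excision and the K\"unneth formula,
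\[H_*(\widehat V,V_0;\La\Pi)\cong\bigoplus_{a=1,2}H_{*-1}(P_a,J_a;\La\Pi)\]
is free of rank $2R^2$ and lies in degree $8$. It follows that the reduced $\La$-homology of $\wt V_0$ is concentrated in degree $7$, where it is the free $\La\Pi$-module on the classes
\[u_{ij}=\pa\big(x_i\times y_j\times[0,1]\big),\qquad v_{ij}=\pa\big(y_i\times x_j\times[0,1]\big),\qquad 1\le i,j\le R.\]
The cycle $u_{ij}$ consists of a copy of $x_i\times y_j$ in $X_0$, a copy in $X_1$, and a cylinder in the tube joining their boundaries. The cycle $v_{ij}$ is similar, with $X_2$ in place of $X_1$.

If we represent the $x_i$ at two different levels $t\neq t'$, the two resulting families of cycles $u_{ij}$ have disjoint images in $V_0$. Hence
\begin{equation}\label{eq:uu}
\lambda(u_{ij},u_{i'j'})=0\quad\text{for all }i,j,i',j'.
\end{equation}
The cycles $u_{ij}$ and $v_{i'j'}$ can meet only in $X_0$, in the set $(x_i\cap y_{i'})\times(y_j\cap x_{j'})$. By Step 1,
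\begin{equation}\label{eq:uv}
\lambda(u_{ij},v_{ij})\in\pm\Pi,\qquad \lambda(u_{ij},v_{i'j'})=0\quad\text{if }(i,j)\ne(i',j').
\end{equation}

\step{Step 3 (Surgery).}
The Hurewicz theorem modulo $2$-primary torsion gives $\pi_7(V_0)\otimes\La\cong H_7(\wt V_0;\La)$. By \eqref{eq:uu} and Lemma \ref{lem:spheres}, there is a power $q$ of $2$ such that the classes $qu_{ij}$ are represented by disjoint embedded framed $7$-spheres in the interior of $V_0$. Let $V$ be the result of surgery on these $R^2$ spheres, and let $\Omega$ be the trace. The boundary and the fundamental group do not change.

Up to homotopy, $\Omega$ is $V_0$ with $8$-cells attached along the $qu_{ij}$. So the reduced $\La$-homology of $\wt\Omega$ is free on the $v_{ij}$. On the other hand, $H_*(\wt\Omega,\wt V;\La)$ is free of rank $R^2$ and lies in degree $7$. The map
\[H_7(\wt\Omega;\La)\longrightarrow H_7(\wt\Omega,\wt V;\La)\]
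records intersection numbers with the surgery spheres, so it is an isomorphism by \eqref{eq:uv}. Therefore $V$ is $\La$-aspherical. Each surgery replaces $S^7\times D^7$ by $D^8\times S^6$, and so raises the Euler characteristic by $2$.

\step{Step 4 (Reflecting twice).}
Shrink the tubes slightly, by deleting from $J_a$ a regular neighborhood of $\pa J_a$ in a second barycentric subdivision. This does not change the PL homeomorphism type of $V_0$. The tubes are now attached away from all mirrors, so the mirrors of $X_0$, $X_1$ and $X_2$ together form a mirror structure on $V$.

This structure is good. Indeed, mirrors from different $X_a$ are disjoint. Since $\pi_1(X_a)$ injects into $\Pi$, the preimage in $\wt V$ of the mirrored part of $\pa X_a$ is a disjoint union of copies of its preimage in $\wt X_a$. There Example 2 applies. By Lemma \ref{lem:reflect}, $V^\sharp$ is $\La$-aspherical with torsion-free fundamental group.

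The free boundary of each $X_a$ is a union of two products. In each of them, one factor has $O(1)$ simplices and the other has $O(R)$. Triangulating products by barycentric subdivision, we see that $J_1$, $J_2$ and the free boundary of $V$ have $O(R)$ simplices. By \eqref{eq:chi}, \eqref{eq:small} and Step 3,
\[\chi^\sharp(V)=\sum_{a=0}^2\chi^\sharp(X_a)-\chi(J_1)-\chi(J_2)+2R^2=2R^2+O(R).\]
Let $D=2^{|S|}$ be the number of copies of $V$ in $V^\sharp$. Then $\chi(V^\sharp)=D\,(2R^2+O(R))$, and $\pa V^\sharp$ has at most $D\cdot O(R)$ simplices.

Now apply Example 1 to $V^\sharp$ with $Y=\pa V^\sharp$, and let $M=(V^\sharp)^\sharp$. This is a closed orientable PL $14$-manifold. By Lemma \ref{lem:reflect} it is $\La$-aspherical with torsion-free fundamental group. By \eqref{eq:chi}, the numbers $\chi^\sharp(V^\sharp)$ and $\chi(V^\sharp)$ differ by at most the number of simplices in the twice subdivided boundary. So $\chi(M)$ is a positive multiple of
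\[\chi^\sharp(V^\sharp)=D\,\big(2R^2+O(R)\big),\]
which is positive for large $R$.
\end{proof}

\section{Proof of Theorem \ref{thm:blocks}}\label{sec:blocks}

We first solve the problem for complexes, and then thicken. Put $d=k-1\in\{2,3\}$. Call a map of connected complexes a \emph{$\La$-equivalence} if it induces isomorphisms on $\pi_1$ and on the $\La$-homology of universal covers. Such a map induces isomorphisms on homology with coefficients in any $\La[\pi_1]$-module, and on $\pi_i\otimes\La$ for $i\ge2$.

\begin{proof}[Proof of Theorem \ref{thm:blocks}]\mbox{}

\step{Step 1 (Aspherical slabs).}
Choose a finite aspherical flag complex $L$ of dimension $d$ with the integral homology of $S^d$. For $d=3$, triangulate the Brieskorn sphere $\Sigma(2,3,7)$. For $d=2$, recall that the presentation complex of Higman's group is acyclic and aspherical \cite{dv}. Glue two copies along the loop representing a generator, and triangulate.

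Let $\mathbb T\subset(\R/\Z)^{L^{(0)}}$ be the union of the coordinate tori spanned by the simplices of $L$, that is, the Salvetti complex. The sum of the coordinates maps $\mathbb T$ to $\R/\Z$. Let $X$ be the corresponding infinite cyclic cover, and $h\colon X\to\R$ the lifted map. As in \cite{bb}, $X$ is a cube complex with one vertex at each integer height. The link of a vertex is the flag complex $OL$ obtained by doubling each vertex of $L$. The ascending and descending links each map isomorphically to $L$ under the projection $OL\to L$.

We claim that for every $R\ge0$ the slab
\[B_R=h^{-1}\big[\tfrac12,\,R+\tfrac12\big]\]
is aspherical. This follows from Leary's construction \cite{leary}, which we recall. The pullback of the universal cover $\wt L\to L$ to $OL$ is the flag complex $O\wt L$. Form a complex of groups over $X$ as follows. At each vertex whose height is not in $\{1,\dots,R\}$, the local group is $\pi_1(L)$ and the local development is the cone on $O\wt L$. All other local groups are trivial. All links in the local developments are flag, so this complex of groups is nonpositively curved. By \cite[Theorem III.$\mathcal C$.4.17]{bh} it comes from the action of a group $G$ on a CAT(0) cube complex $\widehat X$, with quotient $X$.

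Lift $h$ to $\widehat X$. At every vertex whose height is not in $\{1,\dots,R\}$, the ascending and descending links are copies of $\wt L$, and so are contractible. By the Morse lemma \cite[Corollary 2.6]{bb}, the preimage of $B_R$ is homotopy equivalent to $\widehat X$, hence contractible. The group $G$ acts freely on this preimage, with quotient $B_R$. This proves the claim. In particular, the finite $d$-complex $T=h^{-1}(\frac12)$ is connected.

\step{Step 2 (A cell structure on one slab).}
The slab $B_1$ contains the two copies $T_0=h^{-1}(\frac12)$ and $T_1=h^{-1}(\frac32)$ of $T$, and $B_R$ is a chain of $R$ copies of $B_1$. By the Morse lemma, $B_1$ is homotopy equivalent rel $T_0$ to the mapping cone of a cellular map $L\to T_0$.

Since $\pi_1(L)$ is perfect, the plus construction adds finitely many $2$-cells and $3$-cells to $L$ to give a simply connected complex $L'$ with $H_*(L',L)=0$. Then $L'\simeq S^d$, so attaching one more $(d+1)$-cell $e$ makes $L'$ contractible. Thus $B_1\simeq Z_0\cup e$ rel $T_0$, where $Z_0=T_0\cup_LL'$. Because $\dim T=d$, the inclusion of $T_1$ corresponds up to homotopy to a cellular map $T_1\to Z_0$. Let $Z$ be the mapping cylinder of this map, with $e$ attached.

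Then $Z$ is a finite $(d+1)$-complex, homotopy equivalent to $B_1$ rel $T_0\sqcup T_1$. Hence a chain of $R$ copies of $Z$ is homotopy equivalent to $B_R$. Moreover
\begin{equation}\label{eq:plus}
H_*(Z\setminus e,\,T_0;\,\Z[\pi_1Z])\cong H_*(L',L;\,\Z[\pi_1Z])=0,
\end{equation}
because the coefficients are constant on the simply connected complex $L'$.

It now suffices to construct $U$, $N_0$, $N_1$ and the $k$-handle, together with a $\La$-equivalence $f\colon U\to Z$ that restricts to $\La$-equivalences
\[U^\circ\to Z\setminus e\qquad\text{and}\qquad N_i\to T_i,\]
the latter being the same map $N\to T$ for $i=0$ and $i=1$. Property (i) then follows from \eqref{eq:plus}. By van Kampen and Mayer--Vietoris, the copies of $f$ assemble to a $\La$-equivalence $U_R\to B_R$. Since $B_R$ is a finite aspherical complex, this gives (ii).

\step{Step 3 (Thickening for $k=3$).}
For either value of $d$, thicken the $2$-skeleton of $T$ to a $5$-dimensional spin handlebody, with one handle for each cell. Take two copies $K_0,K_1$ of it. Attach further handles of index at most $2$ to obtain a spin thickening $K\supset K_0\sqcup K_1$ of the $2$-skeleton of $Z$. We keep the new attaching regions away from a small ball in $\pa K_0$ and from the corresponding ball in $\pa K_1$.

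By general position, the attaching maps of the $3$-cells $c$ of $Z$ are represented by disjoint embedded $2$-spheres $s_c$ in the interior of $K$. They have trivial normal bundles, since $K$ is spin. For the $3$-cells of $T_0$ and $T_1$, which occur only when $d=3$, we choose the spheres and their framings inside $K_0$ and $K_1$, in the same way in both.

If $d=2$, let $U$ be $K\times[0,1]$ with $3$-handles attached along the spheres $s_c\times\{1\}$. Put $N_i=K_i\times\{0\}$, and let the distinguished handle be the one corresponding to $e$. Collapsing handles to their cores gives the required map $f$, which here is a homotopy equivalence.

\step{Step 4 (A $6$-manifold with zero intersection form).}
From now on $d=3$. For each $3$-cell $c$, attach to $K\times[-1,1]$ two $3$-handles $h_c^+$ and $h_c^-$ along $s_c\times\{1\}$ and $s_c\times\{-1\}$, using the same framing of $s_c$. Call the result $\widehat Q$. Reflection in the interval extends to an orientation-reversing involution $\tau$ of $\widehat Q$, which exchanges $h_c^+$ and $h_c^-$. There is a map $f$ from $\widehat Q$ to the $3$-skeleton $Z^{(3)}$ which collapses $K\times[-1,1]$ to $Z^{(2)}$ and sends both handles onto $c$. Orient their cores so that both map with degree one.

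Slide each $h_c^+$ over $h_c^-$, so that its core represents the chain $h_c^++h_c^-$. For the slide, choose an arc in $K$ from $s_c$ to $\pa K$. Follow it in $K\times\{1\}$, go down the side $\pa K\times[-1,1]$, and follow it back in $K\times\{-1\}$. The arcs can be taken disjoint. For the cells of $T_0$ and $T_1$ we use corresponding arcs in $K_0$ and $K_1$, ending in the balls reserved in Step 3.

Now discard all the handles $h_c^-$. What remains is a $6$-manifold $Q\subset\widehat Q$, with one $3$-handle for each $3$-cell $c$, and $f$ maps that handle to $c$ with degree $2$. So $f\colon Q\to Z^{(3)}$ is a $\La$-equivalence. Let $N_i\subset Q$ be the union of $K_i\times[-1,1]$ and the handles belonging to the cells of $T_i$. Then $N_0$ and $N_1$ are disjoint copies of one manifold $N$, and $f$ restricts on both to the same $\La$-equivalence $N\to T$.

We claim that $\lambda$ vanishes on $H_3(\wt Q;\Z)$. The manifolds $K$, $Q$ and $\widehat Q$ have the same fundamental group. Lift $\tau$ to the universal cover of $\widehat Q$ so that it fixes $\wt K\times\{0\}$ pointwise. This lift reverses orientation and commutes with the deck transformations. By our choice of paths, every $3$-handle of $\wt Q$ represents the sum of a $3$-handle and its image under $\tau$. So $\tau$ fixes every class that comes from $H_3(\wt Q;\Z)$. For two such classes,
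\[\lambda(a,b)=\lambda(\tau a,\tau b)=-\lambda(a,b),\]
and the claim follows.

\step{Step 5 (Thickening for $k=4$).}
Let $\alpha_1,\dots,\alpha_l\in\pi_3(Z^{(3)})$ be the attaching classes of the $4$-cells of $Z$. The map $f$ induces an isomorphism $\pi_3(Q)\otimes\La\to\pi_3(Z^{(3)})\otimes\La$. So there are a power $q$ of $2$ and classes $a_j\in\pi_3(Q)$ with $f_*a_j=q\alpha_j$. By Step 4 and Lemma \ref{lem:spheres}, the classes $2a_j$ are represented by disjoint embedded framed $3$-spheres in the interior of $Q$.

Let $U$ be $Q\times[0,1]$ with $4$-handles attached along these spheres in $Q\times\{1\}$. Regard $N_0$ and $N_1$ as subsets of $Q\times\{0\}\subset\pa U$, and let the distinguished handle be the one corresponding to $e$. The map $f$ extends over each $4$-handle, sending it to its $4$-cell with degree $2q$. Since $2q$ is a unit in $\La$, the maps $U\to Z$ and $U^\circ\to Z\setminus e$ are $\La$-equivalences. By Step 2, this proves Theorem \ref{thm:blocks}.
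\end{proof}

\section{Remarks on the prime two}\label{sec:remarks}

The essential use of $1/2$ is in Step 4 of Section \ref{sec:blocks}, where each $3$-handle is added to its mirror image. This cancels the intersection numbers that would otherwise prevent us from attaching the $4$-handles. It also leaves $2$-torsion in the homology of the universal cover, so the argument gives no information about manifolds whose universal cover is $\mathbb F_2$-acyclic.

The surgeries in Section \ref{sec:main} do not respect any cubical structure, and we do not obtain a nonpositively curved rational homology manifold. For this reason Theorem \ref{thm:main} leaves open whether the inequality proved in \cite{gal,links} extends from $\mathbb F_2$-homology spheres to rational ones.

\begin{qu}
Is there a flag rational homology sphere that violates the Charney--Davis inequality?
\end{qu}

\begin{thebibliography}{99}

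\bibitem{av} G.~Avramidi, \emph{Rational manifold models for duality groups}, Geom. Funct. Anal. \textbf{28} (2018).

\bibitem{aos} G.~Avramidi, B.~Okun, and K.~Schreve, \emph{Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. \textbf{226} (2021).

\bibitem{bb} M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. \textbf{129} (1997).

\bibitem{bh} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{cd} R.~Charney and M.~Davis, \emph{The Euler characteristic of a nonpositively curved, piecewise Euclidean manifold}, Pacific J. Math. \textbf{171} (1995).

\bibitem{davis} M.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{do} M.~Davis and B.~Okun, \emph{Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled Coxeter groups}, Geom. Topol. \textbf{5} (2001).

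\bibitem{dv} E.~Dyer and A.~T.~Vasquez, \emph{Some small aspherical spaces}, J. Austral. Math. Soc. \textbf{16} (1973).

\bibitem{leary} I.~J.~Leary, \emph{Uncountably many groups of type FP}, Proc. London Math. Soc. \textbf{117} (2018).

\bibitem{oai} OpenAI, \emph{The Singer conjecture in dimension four}, preprint, 2026.

\bibitem{wall} C.~T.~C.~Wall, \emph{Surgery on compact manifolds}, 2nd ed., American Mathematical Society, 1999.

\bibitem{gal} \emph{Singer vanishing and Gal's conjecture}, arXiv:2612.19833.

\bibitem{links} \emph{Of links and rings}, arXiv:2612.37506.

\end{thebibliography}

\end{document}
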